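\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[KMS states and a complete devil's staircase]{KMS states, Sturmian layers and a complete devil's staircase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The periodic KMS states of an explicit translation invariant nearest neighbour spin system on $\Z^3$ are determined throughout an interval of positive temperatures. They are layered according to Sturmian sequences, whose density climbs a complete devil's staircase as the temperature is lowered. The phase transitions form a Cantor set of Hausdorff dimension zero.
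\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Th1} Thomsen constructed gauge actions on corners of simple graph $C^*$-algebras whose simplices of KMS states are different for all inverse temperatures in a half-line. He later obtained the same behaviour in the CAR algebra, \cite{Th2}, and with Elliott he characterized the bundles of KMS simplices for flows on simple unital AF algebras, \cite{ET}. These constructions are motivated by statistical mechanics. However, they are assembled from infinitely many independent choices, and it is doubted in \cite{Th2} that the flows there have a physical meaning. The standard models of statistical mechanics are translation invariant and of finite range, and so have only finitely many parameters. Can an infinitely intricate dependence on the temperature occur in such a model, and can it be described exactly?

Physicists have long had a candidate, the \emph{complete devil's staircase}, \cite{Ba}. The system is modulated in one direction, the wave number of the modulation depends continuously on the temperature, it locks at every rational value, and the locked phases take up almost all temperatures. For ground states of one-dimensional systems with convex interactions of infinite range this picture goes back to Hubbard, Bak and Bruinsma, and Aubry, \cite{Hu}, \cite{BB}, \cite{Au}. For finite range and positive temperature the evidence has come from mean-field theory and from series expansions, mainly for the ANNNI model, \cite{Ba}, \cite{FSe}, \cite{FSz}, and parts of the phase diagram of that model were established by Dinaburg and Sinai, \cite{DS}. Layered non-periodic Gibbs measures were constructed by van Enter, Mi\c{e}kisz and Zahradn\'{\i}k for fast decaying interactions of infinite range, \cite{EMZ}. Mi\c{e}kisz and Taati obtained quasicrystalline Gibbs measures for a finite range model on $\Z^4$, without excluding other phases, \cite{MT}. We know of no earlier proof of a complete staircase for a finite range interaction at positive temperature.

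We give such a proof for a model on $\Z^3$ with two Ising spins at each site, nearest neighbour pair interactions and no hard constraints. For inverse temperatures $\beta\in[\frac12,2]$ we show the following.
\begin{itemize}
\item There is exactly one translation invariant KMS state. Its pure phases are indexed by the Sturmian sequences of a density $\rho(\beta)$, and every periodic KMS state is a mixture of them.
\item The function $\rho$ is continuous and non-decreasing. It takes every value in $[0,\frac13]$, and each rational value inside its range is taken on an interval of positive length.
\item The remaining temperatures lie in a Cantor set of Hausdorff dimension zero. The free energy is continuously differentiable, but it is singular at every point of this set.
\end{itemize}
The precise statement is Theorem \ref{main}. The model is designed for the purpose and is strongly anisotropic. We say nothing about the ANNNI model, and we do not classify the non-periodic KMS states, such as those with interfaces.

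In our model one of the two spins orders within each horizontal layer. The other remains disordered and transmits a repulsion between layers of the same sign, which decays exponentially with the distance. Thermal fluctuations modify this repulsion at every layer it passes, and over long distances the correction is as large as the repulsion itself. Moreover, layers are arbitrarily close to coexistence, so that large droplets are not uniformly suppressed. We deal with the first difficulty by proving that the \emph{sign} of the repulsion survives at all distances. We deal with the second by comparing only true equilibrium states, so that no metastable free energies or cluster expansions are needed.

Several of the tools are borrowed. Chessboard estimates are transferred to all invariant Gibbs measures in the manner of Biskup and Koteck\'y, \cite{BK}. The exchange of clusters between two copies of a system comes from van den Berg, \cite{vdB}, and Sheffield, \cite{Sh}. That Sturmian order is forced by a gain from exchanging tails is the idea behind the crossing lemma of Aubry and Le Daeron, \cite{AD}.

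The sections are arranged as follows.
\begin{itemize}
\item Section \ref{recap} defines the model and states the theorem.
\item Section \ref{phases} shows that every layer is ordered.
\item Section \ref{compare} determines the sign of the influence of one layer on a distant one.
\item Section \ref{tails} turns this sign into an inequality between pressures.
\item Section \ref{periodic} identifies the periodic Gibbs measures.
\item Section \ref{stair} constructs the staircase and returns to KMS states.
\end{itemize}

\section{Recap on Gibbs measures and Sturmian sequences}\label{recap}

A site $x=(u,z)\in\Z^2\times\Z$ has \emph{level} $z$, and the sites of a given level form a \emph{layer}. Bonds inside a layer are \emph{horizontal} and the others \emph{vertical}. Each site carries a spin $\sigma_x=(s_x,\psi_x)\in\{\pm1\}^2$. Given $K,\lambda>0$, set $h=7\lambda/4$ and
\begin{equation}\label{model}
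U_x=Ks_x(s_{x+e_1}+s_{x+e_2})+s_x\psi_x+hs_x+\lambda\psi_{x-e_3}(\psi_x-2s_x).
\end{equation}
Our model has the Hamiltonian $H=-\sum_xU_x$, and $p(\beta)$ denotes its pressure. A measure is \emph{periodic} when it is invariant under a subgroup of finite index in $\Z^3$. For the standard facts on Gibbs measures we refer to \cite{Ge}.

For $\rho\in[0,1]$ and $\theta\in[0,1)$ define $a\in\{\pm1\}^{\Z}$ by letting $a_z=-1$ exactly when $\lfloor\theta+(z+1)\rho\rfloor>\lfloor\theta+z\rho\rfloor$. Let $X_\rho$ be the closure of the set of these sequences, and $\nu_\rho$ the law of $a$ when $\theta$ is uniformly distributed. The shift on $X_\rho$ is minimal and $\nu_\rho$ is its only invariant probability measure. When $\rho$ is rational with denominator $q$, the set $X_\rho$ has $q$ points. When $\rho$ is irrational it is a Cantor set with $n+1$ words of each length $n$.

A set of words is \emph{balanced} when the numbers of minus signs in any two of its words of equal length differ by at most one. We use three classical facts, cf. \cite{MH} and Chapter 2 of \cite{Lo}.
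\begin{itemize}
\item[S1)] A set of words which is closed under taking subwords is unbalanced if and only if it contains $+w+$ and $-w-$ for some word $w$.
\item[S2)] The words of $X_\rho$ form a balanced set. A recurrent sequence whose words form a balanced set lies in $X_\rho$, where $\rho$ is its density of minus signs.
\item[S3)] Let $r\in(0,1)$ be rational with denominator $q$. There are words $W$ and $W_\pm$ of length at most $q$ such that the sequence with period $W^nW_\pm$ lies in $X_{r^\pm_n}$ for all $n\geq 1$, where $r_n^-<r<r_n^+$ and $r_n^\pm\to r$. They are the Christoffel words of $r$ and of its two Farey parents.
\end{itemize}

\begin{thm}\label{main}
Let $\lambda>0$ be sufficiently small and let $K$ be sufficiently large, depending on $\lambda$. There is a continuous non-decreasing function $\rho:[\frac12,2]\to[0,\frac12]$ with $\rho(\frac12)=0$ and $\rho(2)\geq\frac13$ such that the following holds.
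\begin{itemize}
\item[i)] For $\beta\in[\frac12,2]$ and $a\in X_{\rho(\beta)}$ there is an extremal Gibbs measure $\mu^a$ at inverse temperature $\beta$ under which layer $z$ has a unique infinite cluster of constant $s$, with sign $a_z$. It is invariant under horizontal translations. The map $a\mapsto\mu^a$ is continuous and injective, and takes the shift to the vertical translation.
\item[ii)] The only $\Z^3$-invariant Gibbs measure is $\int\mu^a\,\mathrm d\nu_{\rho(\beta)}(a)$, and every periodic Gibbs measure is a mixture of the $\mu^a$.
\item[iii)] For every rational $r$ with $0<r<\rho(2)$, the set $\rho^{-1}(r)$ is an interval of positive length.
\item[iv)] The set $\mathcal T$ where $\rho$ is not locally constant is a Cantor set of Hausdorff dimension zero. The pressure is $C^1$ on $[\frac12,2]$, but $p'$ is not H\"older continuous in any neighbourhood of a point of $\mathcal T$.
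\end{itemize}
\end{thm}

The proof needs slightly more general systems. A \emph{stack} consists of an interval of levels, an inverse temperature $\beta\in[\frac12,2]$, fields $h_z\in[-3,3]$ and couplings $\lambda_z\in[0,\lambda]$. Its Hamiltonian is given by \eqref{model} with $h$ and $\lambda$ replaced by $h_z$ and $\lambda_z$ at level $z$, and with bonds that leave the stack omitted. When we speak of \emph{the stack $[1,M]$} we mean that $h_z=h$ and $\lambda_z=\lambda$.

From now on \emph{invariant} means invariant under horizontal translations. For an invariant measure $\omega$ we write $\omega(s_z)$, $\omega(U_z)$ etc. for expectations at a site of level $z$. If the stack has finite height we let $\Ent(\omega)$ be the entropy per unit area. Its pressure is then
$$
P=\max_\omega\Big(\Ent(\omega)+\beta\sum_z\omega(U_z)\Big),
$$
and the maximizers are the invariant Gibbs measures. The \emph{deficit} $d(\omega)\geq0$ is the amount by which $\omega$ falls short of the maximum. The pressure of the stack $[1,M]$ differs from $Mp(\beta)$ by at most $6\lambda$.

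The letter $C$ and the symbol $O(\cdot)$ stand for absolute constants, which may change from line to line. Constants that depend on $\lambda$ and $K$ are written $C_K$. We first take $\lambda$ small, and then $K$ so large that the number $\varepsilon$ in Lemma \ref{peierls} satisfies
\begin{equation}\label{eps}
K^2\varepsilon\leq\lambda^{2000}.
\end{equation}

\section{Phases}\label{phases}

A horizontal bond $\{x,y\}$ is \emph{broken} when $s_x\neq s_y$.

\begin{lemma}\label{peierls}
There is an $\varepsilon=Ce^{-K/4}$ such that the estimate
\begin{equation}\label{P}
\omega(\text{all bonds in $B$ are broken})\leq\varepsilon^{|B|}
\end{equation}
holds for all finite sets $B$ of horizontal bonds in each of the following cases.
\begin{itemize}
\item[a)] $\omega$ is an invariant Gibbs measure of a stack of finite height.
\item[b)] $\omega$ is almost any $\Z^2$-ergodic component of a $\Z^3$-invariant Gibbs measure of \eqref{model}.
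\end{itemize}
In case b) the restriction of $\omega$ to the stack $[1,M]$ has mean deficit at most $C$.
\end{lemma}
\begin{proof}
Consider first a stack of finite height over a horizontal torus of even side $N$. Its Gibbs measure is reflection positive for reflections in vertical planes of sites. The chessboard estimate, \cite{Bi}, therefore bounds the probability of an intersection of events, one for the column over each unit square, by the product of the $N^{-2}$'th powers of the probabilities of their disseminations by reflections.

At least half of the bonds in $B$ are parallel, and we assign each of these to the unit square on a fixed side of it. If a square receives $k$ bonds, the disseminated event requires $N^2/2$ broken bonds in each of $k$ layers. Setting $s=1$ in these layers multiplies the Boltzmann weight by at least $e^{(\beta K-C)N^2k}$, and this map is at most $2^{N^2k}$-to-one. The disseminated event thus has probability at most $(Ce^{-K/2})^{N^2k}$, which gives \eqref{P} on the torus.

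Now let $B_1,\dots,B_n$ lie in disjoint sets of layers, let $L$ exceed their diameters, and let $1_{B_i}$ be the indicator that $B_i$ is broken. Expand the product of the factors $1+(e^t-1)1_{B_i+v}$ over $i$ and $v\in L\Z^2$, and use the torus estimate. This shows that adding $t\sum_{i,v}1_{B_i+v}$, $t>0$, to $-\beta H$ raises the pressure by at most $L^{-2}(e^t-1)\sum_i\varepsilon^{|B_i|}$. By the variational principle, every invariant $\omega$ satisfies
\begin{equation}\label{ld}
\sum_i\big(t\,\omega(1_{B_i})-(e^t-1)\varepsilon^{|B_i|}\big)\leq L^2d(\omega).
\end{equation}
In case a) we have $d(\omega)=0$, and we let $t\to0$.

In case b) the restriction of the $\Z^3$-invariant measure to $M$ layers has entropy at least $M$ times its entropy per site. Its deficit is therefore at most $C$. Since entropy is affine, this is also the mean deficit of the components. Take a family of about $M/C_B$ vertical translates of $B$ in disjoint layers of $[1,M]$, where $C_B$ is the height of $B$, and apply \eqref{ld} to those which contribute a positive term. Averaging over $\omega$ and letting $M\to\infty$ gives $t\,\omega(1_B)\leq(e^t-1)\varepsilon^{|B|}$ almost surely. Finally let $t\to0$.
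\end{proof}

Under \eqref{P} the Peierls argument applies in each layer. Almost surely there is a unique infinite cluster of constant $s$, and its complement has finite components. We call its sign $a_z$ the \emph{label} of layer $z$. A spin $s_x$ differs from its label with probability at most $\varepsilon$. The label can be read off from a large square with an error probability that tends to zero with the size of the square, uniformly over measures satisfying \eqref{P}.

\begin{defn}
A \emph{phase} of a stack is an invariant Gibbs measure which satisfies \eqref{P} and whose labels are almost surely constant.
\end{defn}

By Lemma \ref{peierls}, every invariant Gibbs measure of a stack of finite height is a convex combination of phases, and so are the $\Z^3$-invariant Gibbs measures of \eqref{model}. If a sequence of phases converges weakly, and the parameters and labels converge too, the limit is a phase with the limiting labels.

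\section{Comparing two phases}\label{compare}

\subsection{The exchange graph}
Let $\mu,\mu'$ be phases of two stacks, and let $Z$ be an interval of levels on which their labels agree. Assume that the stacks have the same $\beta$, the same fields in $Z$, and the same vertical bonds and couplings at the sites of $Z$. Let $(\sigma,\sigma')$ be a coupling of $\mu$ and $\mu'$. We define a random graph.

A site $x$ of level $z\in Z$ is \emph{quiet} when $s_x=s'_x=a_z$. A horizontal bond in $Z$ is open when neither endpoint is quiet. The horizontal components of the non-quiet sites are called \emph{islands}. For a vertical bond with an endpoint in $Z$, let $\mathsf w$ be the product of its Boltzmann weights in $\sigma$ and $\sigma'$. Let $\tilde{\mathsf w}$ be the same product after $\sigma$ and $\sigma'$ have been exchanged at one endpoint. Given the spins, we open these bonds independently with probabilities
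$$
1-\min(1,\tilde{\mathsf w}/\mathsf w)\leq24\lambda .
$$
\emph{Clusters} are the components of the graph of open bonds.

\begin{lemma}\label{swap}
Suppose that $\sigma$ and $\sigma'$ are independent, or that $\mu=\mu'$ and they are conditionally independent given their common restriction to a finite set. Let $V$ be a finite set which is a union of clusters contained in $Z$, chosen as a function of the graph. Exchanging $\sigma$ and $\sigma'$ on $V$ preserves the joint law of the spins and the graph.

If $\beta$ and the fields in $Z$ agree only up to $\theta$, and the graph is defined from the first stack, then the exchange changes probabilities by a factor at most $e^{CK\theta|V|}$.
\end{lemma}
\begin{proof}
Fix $V$ and condition on the spins outside $V$. In the joint law a closed vertical bond has weight $\min(\mathsf w,\tilde{\mathsf w})$, which is unchanged by an exchange at either endpoint. A closed horizontal bond has a quiet endpoint, so the same is true of its weight. The weight of an open bond is unchanged by an exchange at both endpoints. The on-site weights, the set of quiet sites and any condition $\sigma_x=\sigma'_x$ are unchanged as well. This proves the first statement. In the second, the difference of the two Hamiltonians contributes the stated factor.
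\end{proof}

The \emph{size} of a box is the sum of its three side lengths.

\begin{lemma}\label{paths}
Let $D\geq1$, set $m=\lceil D/100\rceil$, and let $B$ be a box in $Z$ of size at most $2D$. There is an event $\mathcal E$, depending only on the spins and of probability at most $\lambda^{6D}$, with the following property. Given any spins outside $\mathcal E$ and any $k\leq D$, the probability that some $x\in B$ is connected to a site at vertical distance $\geq k$ or horizontal distance $\geq m$ from $x$ is at most $C_0^D\lambda^k$. Here $C_0\geq1$ is an absolute constant.
\end{lemma}
\begin{proof}
Any given $\ell$ bonds are all broken in $\sigma$ or $\sigma'$ with probability at most $(2\sqrt\varepsilon)^\ell$, since half of them must be broken in the same copy. The islands are therefore finite. The outer boundary of an island is a dual circuit of such bonds, and different islands have disjoint boundaries.

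A \emph{chain} is a sequence $x_0,y_0,\dots,x_j,y_j$ with $x_0\in B$, in which $x_{i+1}$ is a vertical neighbour of $y_i$, and $y_i$ either equals $x_i$ or lies in the same island. No island may be used twice. The \emph{travel} of the chain is $\sum_i|y_i-x_i|_1$. Let $\mathcal E$ be the event that some chain with $j\leq D$ has travel at least $m$. The boundaries of its islands then have total length $\ell\geq m$. The chain and the boundaries can be chosen in at most $C^{D+\ell}$ ways. Hence $\mathcal E$ has probability at most $C^D(C\sqrt\varepsilon)^m\leq\lambda^{6D}$, by \eqref{eps}.

If a connection as in the statement exists, choose one with the fewest vertical bonds. It defines a chain. Outside $\mathcal E$ it has at least $k$ vertical bonds, and the first $k$ of them are distinct and are joined with total travel less than $m$. There are at most $C^D$ such sequences of bonds, and each is open with probability at most $(24\lambda)^k$.
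\end{proof}

\begin{cor}\label{local}
Let $k\geq1$. Let $\mu,\mu'$ be phases with the same labels at the levels $Z$ at distance $<k$ from $z$. Suppose that the couplings at $Z$ agree, and that $\beta$ and the fields in $Z$ agree up to $\theta$.
\begin{itemize}
\item[a)] If $F$ depends on the spins at $x$, $x+e_1$ and $x+e_2$, where $x$ has level $z$, then
$$|\mu(F)-\mu'(F)|\leq C\|F\|_\infty\big((C\lambda)^k+Kk^3\theta\big).$$
If $F$ also depends on $\sigma_{x-e_3}$, this holds with $(C\lambda)^{k-1}$ in place of $(C\lambda)^k$.
\item[b)] If $\theta=0$, the restrictions of $\mu$ and $\mu'$ to layer $z$ have an invariant coupling under which the spins at a site differ with probability at most $(C\lambda)^k$.
\item[c)] A phase of a given stack is determined by its labels, and it is an extremal Gibbs measure.
\end{itemize}
\end{cor}
\begin{proof}
Take $\sigma$ and $\sigma'$ independent. By Lemma \ref{paths} with $D=100k$, the cluster of $x$ stays at distance $<k$ from $x$, except with probability $(C\lambda)^k$. Exchanging the clusters of the sites on which $F$ depends gives a).

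For b), exchange all finite clusters in $Z$ that meet layer $z$. This preserves the law, being a limit of finite exchanges. Now couple the old $\sigma$ with the new $\sigma'$.

The first part of c) follows from the argument for a), applied to any local $F$ as $k\to\infty$. The same argument works when $\mu'$ is any Gibbs measure with $\mu'\leq2\mu$, since the exceptional probabilities are at most doubled. So $\mu$ is extremal.
\end{proof}

\subsection{The sign of the influence}
In this subsection $\mu$ and $\mu'$ are phases of two stacks which have the same $\beta$, contain level $0$, and have the same levels, fields and couplings for $z\geq1$. Their labels agree for $z\geq1$, while $a_0=-1$ and $a_0'=1$. Set
$$\delta=\mu'-\mu,\qquad\alpha_z=\delta(\psi_z).$$
We want to show that $\alpha_z>0$. To do so we must bound $\delta(F)$ by a multiple of $\alpha_z$, for all local functions $F$.

When $F$ depends on a box of size at most $D$, set
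$$
\|F\|_D=(\mu+\mu')(|F|)+\lambda^D\|F\|_\infty .
$$
Let $A\geq1$ be an absolute constant, to be fixed in Lemma \ref{large}. For $z\geq1$ let $N_z$ be the least number such that
$$
|\delta(F)|\leq N_zA^D\|F\|_D
$$
for all $D$ and all $F$ that depend on a box of size at most $D$ in the levels $\geq z$. The inequality also holds for $z=0$ with $N_0=1$, and $1=N_0\geq N_1\geq\cdots$. Set
$$
N_z^*=\max_{1\leq j\leq z}(\lambda/10)^jN_{z-j}.
$$

\begin{lemma}\label{large}
The constant $A$ can be chosen such that $|\delta(F)|\leq\frac12N_z^*A^D\|F\|_D$ whenever $D>200$, $z\geq1$ and $F$ depends on a box of size at most $D$ in the levels $\geq z$.
\end{lemma}
\begin{proof}
The constants $C$ in this proof do not depend on $A$. We may assume that $\|F\|_D=1$, so that $\|F\|_\infty\leq\lambda^{-D}$, and that the box $B$ has size exactly $D$. Set $m=\lceil D/100\rceil$ and $\kappa=C_0^D\lambda^m$. Then $\lambda^m\leq\kappa\leq\frac12$.

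Suppose that $F'$ depends on a box of size at most $2D$ in the levels $\geq k$, where $1\leq k\leq D$. Exchanging the clusters of this box, we get from Lemmas \ref{swap} and \ref{paths} that
\begin{equation}\label{crude}
|\delta(F')|\leq C_0^D\lambda^k(\mu+\mu')(|F'|)+2\lambda^{6D}\|F'\|_\infty .
\end{equation}
If $z\leq2m$ this gives $|\delta(F)|\leq3C_0^D\lambda^z$, which suffices when $A\geq60C_0$. So assume that $z>2m$.

\emph{Step 1: Conditioning on a shell.} Let $S$ be the set of sites of the stack at $\ell^\infty$-distance $m$ from $B$. It lies in the levels $\geq z-m>m$. Set
$$g(\eta)=\mu(F\mid\sigma_S=\eta)-\mu(F).$$
Both measures have the same conditional distributions inside $S$, so $\delta(F)=\delta(g)$.

Take two independent copies of $\mu$. Call $\eta$ \emph{regular} when $\mathcal E$ has conditional probability at most $\lambda^{3D}$ given $\sigma_S=\eta$. The other $\eta$ have total probability at most $\lambda^{3D}$. When no cluster meets both $B$ and $S$, we can exchange the clusters of $B$ without changing $\sigma_S$. Hence for regular $\eta$,
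$$
|g(\eta)|\leq\kappa\big(\mu(|F|\mid\sigma_S=\eta)+\mu(|F|)\big)+2\lambda^{2D}.
$$
The same inequality for $|F|$ in place of $F$ shows that $\mu(|F|\mid\sigma_S=\eta)\leq4$. Let $f$ be equal to $g$ at regular $\eta$ and zero elsewhere. Then
\begin{equation}\label{fg}
\|f\|_\infty\leq7\kappa,\qquad\mu(|g-f|)\leq2\lambda^{2D}.
\end{equation}

\emph{Step 2: Splitting the shell.} The box bounded by $S$ has size between $D$ and $D+6m$. Cut its longest side in the middle by a slab of width $2m$. Let $S_0$ be the part of $S$ in the slab, and $S_1,S_2$ the parts on its two sides. Each of the sets $S_0\cup S_i$ lies in a box of size at most $\frac56D+7m+\frac12\leq0.95D$.

Let $\sigma,\sigma'$ be copies of $\mu$ which agree on $S_0$ and are conditionally independent given their restriction to $S_0$. Let $T$ exchange them on $S_2$, and set
$$
\varphi=f(\sigma)+f(\sigma'),\qquad Y=\varphi-\varphi\circ T,\qquad\vartheta=\operatorname{sign}Y .
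$$
Note that $\vartheta\circ T=-\vartheta$. We claim that
\begin{equation}\label{second}
\E|Y|\leq C\kappa^2 .
\end{equation}
Form the exchange graph in the whole stack. Its clusters are finite by Lemma \ref{paths}. Let $\mathcal G$ be the event that $S_1$ is not connected to $S_2$, and that $B$ is not connected to both of them. Given spins outside $\mathcal E$, a connection from $S_1$ to $S_2$ has probability at most $C_0^D\lambda^{2m}\leq\kappa^2$. Connections from $B$ to $S_1$ and to $S_2$ in different clusters have probability at most $\kappa^2$, by the van den Berg--Kesten inequality, \cite{vdBK}, for the vertical bonds. So $\mathcal G$ fails with conditional probability at most $2\kappa^2$.

On $\mathcal G$, exchange the clusters of $S_2$ if $B$ is not connected to $S_2$, and exchange the clusters of $S_2\cup B$ otherwise. This preserves the law, acts as $T$ on $S$, and leaves $F(\sigma)+F(\sigma')$ unchanged. Therefore
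$$
\E\big[(F(\sigma)+F(\sigma')-2\mu(F))\,\vartheta1_{\mathcal G}\big]=0,\qquad
\E[(\varphi\circ T)\,\vartheta1_{\mathcal G}]=-\E[\varphi\,\vartheta1_{\mathcal G}].
$$
Removing $1_{\mathcal G}$ from the first identity costs at most $8\kappa^2+4\lambda^{5D}$. If we then condition on $(\sigma_S,\sigma'_S)$ and use \eqref{fg}, we get $|\E[\varphi\vartheta]|\leq C\kappa^2$. The second identity now gives \eqref{second}, since $\varphi$ is bounded by $C$.

\emph{Step 3: The estimate.} Write $T(\sigma,\sigma')=(\tau,\tau')$, and set
$$f_1=\E[f(\tau)\mid\sigma],\qquad f_2=\E[f(\tau')-f(\sigma')\mid\sigma].$$
Then $f_i$ depends only on $S_0\cup S_i$, $\|f_i\|_\infty\leq14\kappa$ and $f=f_1+f_2+\E[Y\mid\sigma]$. By \eqref{fg} and \eqref{second}, the function $g_0=g-f_1-f_2$ satisfies $\mu(|g_0|)\leq C\kappa^2$ and $\|g_0\|_\infty\leq C\lambda^{-D}$. Applying \eqref{crude} to $|g_0|$ with $k=m$ gives $\mu'(|g_0|)\leq C\kappa^2$, and hence $\|g_0\|_{2D}\leq C\kappa^2$. It follows that
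$$
|\delta(F)|\leq CN_{z-m}\big(A^{0.95D}\kappa+A^{2D}\kappa^2\big)
=CN_{z-m}A^D\lambda^m\big(A^{-D/20}C_0^D+A^DC_0^{2D}\lambda^m\big).
$$
Since $D/100\leq m\leq D$, we can first choose $A$ large and then $\lambda$ small so that this is at most $\frac12A^D(\lambda/10)^mN_{z-m}$.
\end{proof}

From now on $A$ is fixed and is absorbed in $C$. Let $F$ depend on a box of size at most $202$ in the levels $\geq z$. Then $|\delta(F)|\leq CN_z\|F\|_\infty$, and in particular $|\alpha_z|\leq CN_z$. Suppose in addition that $F$ vanishes whenever the spins $s_x$ of positive level in the box agree with their labels. Using the norm $\|F\|_{204}$ and \eqref{eps}, we then find that
\begin{equation}\label{rare}
|\delta(F)|\leq C\lambda^{204}N_z\|F\|_\infty .
\end{equation}

\begin{prop}\label{sign}
Let $n\geq0$ and suppose that $\lambda_z=\lambda$ for $1\leq z\leq n$. Then
$$
\alpha_n\geq\tfrac9{10}(\lambda/10)^n\qquad\text{and}\qquad N_z\leq C(C\lambda)^{z-n}\alpha_n\quad\text{for }z\geq n .
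$$
\end{prop}
\begin{proof}
Let $z\geq1$, and let $F$ depend on a box $B$ of size at most $D\leq200$ in the levels $\geq z$, with $\|F\|_D=1$. Replace the spins $s_x$ in $F$ by their labels. By \eqref{rare} this changes $\delta(F)$ by $O(\lambda^4N_z)$. The resulting function $\hat F$ of $\psi_B$ satisfies $\|\hat F\|_\infty\leq C\mu(|F|)\leq C$, because every configuration $\psi_B$ has conditional probability at least $1/C$ given the spins $s$.

Take the conditional expectation of $\hat F$ given all spins other than $\psi_B$, and again replace $s$ by the labels. What remains is a function of the spins $\psi_x$ immediately below and above $B$, and these enter through fields of size $O(\lambda)$. It therefore equals a constant, plus a linear function with coefficients $O(\lambda)$, plus $O(\lambda^2)$. Hence
$$
|\delta(F)|\leq C\big(\lambda|\alpha_{z-1}|+\lambda N_z+\lambda^2N_{z-1}\big).
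$$
Together with Lemma \ref{large} this gives an absolute constant $C_1\geq1$ such that
\begin{equation}\label{rec1}
N_z\leq\max\big\{C_1(\lambda|\alpha_{z-1}|+\lambda^2N_{z-1}),\ \tfrac12N_z^*\big\}.
\end{equation}
For $x$ of level $z$, the conditional expectation of $\psi_x$ given all other spins is
\begin{equation}\label{tanh}
\tanh\beta\big(s_x+\lambda_z\psi_{x-e_3}+\lambda_{z+1}(\psi_{x+e_3}-2s_{x+e_3})\big).
\end{equation}
The same expansion thus gives
\begin{equation}\label{rec2}
\alpha_z=\frac{\beta\lambda_z}{\cosh^2\beta}\,\alpha_{z-1}+O(\lambda N_z+\lambda^2N_{z-1}).
\end{equation}
Note that $\beta/\cosh^2\beta\geq0.14$ on $[\frac12,2]$. By \eqref{tanh} we also have $\alpha_0=2\tanh\beta+O(\lambda)\geq\frac9{10}$.

Set $C_2=20C_1$, so that $N_0\leq C_2\alpha_0$. We show by induction that $\alpha_z\geq(\lambda/10)\alpha_{z-1}$ and $N_z\leq C_2\alpha_z$ for $1\leq z\leq n$. If this holds below level $z$, then $N_z^*\leq C_2(\lambda/10)\alpha_{z-1}$, and \eqref{rec1} gives $N_z\leq C_2(\lambda/10)\alpha_{z-1}$. By \eqref{rec2},
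$$\alpha_z\geq(0.14\lambda-C\lambda^2)\alpha_{z-1}\geq(\lambda/10)\alpha_{z-1},$$
and both claims follow.

For $z>n$, \eqref{rec1} gives $N_z\leq\max\{C\lambda N_{z-1},N_z^*\}$. Since $(\lambda/10)^{n-j}N_j\leq C_2\alpha_n$ for $j\leq n$, the last assertion follows by another induction.
\end{proof}

\section{Exchanging tails}\label{tails}

Fix $\beta$. In this section a finite sequence of fields in $[-2,2]$, read from the bottom, stands for the stack with these fields and with all couplings equal to $\lambda$. Concatenation places one stack on top of another. For a word $w$, set $\gamma_w=(\lambda/10)^{|w|+1}$.

\begin{prop}\label{twist}
Let $\cL,\cL',\cR,\cR'$ be sequences of fields, and suppose that the last $|w|$ entries of $\cL$ and $\cL'$ agree. Assume that
\begin{itemize}
\item $\cL\cR$ has a phase whose labels in $\cL$ end with $+w$ and whose labels in $\cR$ begin with $+$, and
\item $\cL'\cR'$ has a phase whose labels in $\cL'$ end with $-w$ and whose labels in $\cR'$ begin with $-$.
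\end{itemize}
Then $P(\cL\cR')+P(\cL'\cR)\geq P(\cL\cR)+P(\cL'\cR')+\gamma_w$.
\end{prop}
\begin{proof}
Number the levels of $\cR$ by $j=1,2,\dots$, and give the top level of $\cL$ and $\cL'$ the number $0$. Let $y$ be the labels in $\cR$ of the first phase, so that $y_1=1$. For $t\in[0,1]$ we deform $\cL\cR$ and $\cL'\cR$ by adding $tG$ to $\sum_zU_z$ in each column, where
$$
G=\sum_{j\geq1}y_js_j-\lambda\psi_0(\psi_1-2s_1).
$$
Denote the resulting stacks by $\cL\cR_t$ and $\cL'\cR_t$. At $t=1$ the two parts are decoupled.

Order the words of length $|w|+1$ by the last letter at which they differ, with $+$ larger than $-$. A phase of $\cL\cR_t$ or $\cL'\cR_t$ is called \emph{good} when its labels in $\cR$ are $y$ and its labels at the levels $-|w|,\dots,0$ form a word $\geq+w$. Otherwise it is \emph{bad}.

\emph{Step 1.} If $\omega$ is good and $\omega'$ is bad, for the same $t$ but possibly for different lower parts, then
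\begin{equation}\label{rank}
\omega(G)\geq\omega'(G)+\gamma_w .
\end{equation}
Suppose first that the labels of $\omega'$ differ from $y$ at $n\geq1$ levels of $\cR$. Each of them contributes at least $2-4\varepsilon$ to $\omega(G)-\omega'(G)$. By Corollary \ref{local}, the other levels of $\cR$ contribute at most $C\lambda(n+1)$ in absolute value. The last term of $G$ contributes at most $6\lambda$. So the difference is at least $1$.

Suppose instead that both phases have labels $y$ in $\cR$. The highest level where their labels differ is then $-n$ for some $0\leq n\leq|w|$, and there $\omega$ has label $+$. After renumbering the levels, Proposition \ref{sign} applies to $\delta=\omega-\omega'$. It shows that $\alpha=\delta(\psi_0)\geq\frac9{10}(\lambda/10)^n$. Together with \eqref{rare} it shows that $\sum_{j\geq 1}|\delta(s_j)|\leq C\lambda^4\alpha$. Replacing $\psi_1$ by its conditional expectation \eqref{tanh}, we get
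$$
\delta\big(\psi_0(\psi_1-2s_1)\big)=-(2-\tanh\beta)\alpha+O(\lambda\alpha).
$$
Hence $\delta(G)\geq\lambda\alpha/2\geq\gamma_w$.

\emph{Step 2.} Fix one of the two lower parts. If there is a good phase at $t_0$, then all phases at all $t>t_0$ are good.

By the variational principle, phases $\omega_t$ and $\omega_{t'}$ at $t<t'$ satisfy
\begin{equation}\label{convex}
\beta\omega_t(G)\leq\frac{P(t')-P(t)}{t'-t}\leq\beta\omega_{t'}(G),
\end{equation}
where $P(t)$ is the pressure. There are only finitely many label sequences, so the set of $t$ with a good phase is closed. Let $t$ be in this set. If there were bad phases at $t_k\downarrow t$, a subsequence would converge to a bad phase at $t$. By \eqref{convex} its value on $G$ would be at least that of the good phase, contrary to \eqref{rank}. So the set contains $[t_0,1]$.

Now let $t>t_0$. A limit of good phases at $t_k\uparrow t$ is a good phase, and by \eqref{convex} it minimizes $G$ among the phases at $t$. By \eqref{rank} there is no bad phase at $t$.

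\emph{Step 3.} The stack $\cL\cR_0$ has a good phase, so all phases of $\cL\cR_t$ are good for $t>0$. The same argument with all signs reversed applies to $\cL'\cR'$. At $t=1$, where the parts decouple, it shows that the labels of every phase of $\cL'$ end with a word $\leq-w$. Thus $\cL'\cR_1$ has no good phase. By Step 2, $\cL'\cR_t$ has no good phase for any $t$.

It follows from \eqref{rank} and \eqref{convex} that $P(\cL\cR_t)-P(\cL'\cR_t)$ has derivative at least $\beta\gamma_w$ almost everywhere. Integration gives
$$
P(\cL)-P(\cL')\geq P(\cL\cR)-P(\cL'\cR)+\beta\gamma_w .
$$
By symmetry, $P(\cL')-P(\cL)\geq P(\cL'\cR')-P(\cL\cR')+\beta\gamma_w$. Add the two inequalities and use that $2\beta\geq1$.
\end{proof}

We next apply this at many places simultaneously. Let $a$ be a word of length $M$. We say that an invariant measure $\omega$ on the stack $[1,M]$ \emph{$(R,\Delta)$-follows} $a$ when for each level $z$ there is a phase $\mu_z$ of \eqref{model}, at an inverse temperature within $\Delta$ of $\beta$, such that
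\begin{itemize}
\item $\omega(s_z)=\mu_z(s_z)$, and
\item the labels of $\mu_z$ agree with $a$ at the levels of $[1,M]$ within distance $R$ of $z$.
\end{itemize}

\begin{prop}\label{count}
Suppose that $\omega$ and $\omega'$ $(R,\Delta)$-follow $a$ and $a'$. Let $\mathcal I$ be a set of disjoint blocks of levels, on each of which $a$ reads $+w+$ and $a'$ reads $-w-$. Then for $0<\theta\leq\gamma_w/8$,
$$
\theta|\mathcal I|\leq2d(\omega)+2d(\omega')+C\theta\Big(1+M\big((C\lambda)^R+KR^3(\theta+\Delta)\big)\Big).
$$
\end{prop}
\begin{proof}
For a word $b$, let $\Phi(b)$ be the pressure of the stack with fields $h+\theta b_z$. Given $\mathcal J\subseteq\mathcal I$, form words $b,b'$ from $a,a'$ by exchanging their tails just before the last letter of each block in $\mathcal J$. Choose $\mathcal J$ to maximize $\Phi(b)+\Phi(b')-\gamma_w|\mathcal J|/2$. Let $\pi,\pi'$ be phases of the two resulting stacks. Let $n$ be the total number of places where their labels differ from $b$ and $b'$, respectively.

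Each block in $\mathcal I\setminus\mathcal J$ contains such a place. Otherwise Proposition \ref{twist} would show that adding the block to $\mathcal J$ raises $\Phi(b)+\Phi(b')$ by at least $\gamma_w$. Hence
\begin{equation}\label{IJ}
|\mathcal I|\leq|\mathcal J|+n .
\end{equation}
Use $\omega$ and $\omega'$ as trial measures for $\Phi(a)$ and $\Phi(a')$, and use that $\pi$ and $\pi'$ have non-negative deficit in the stack $[1,M]$. This gives
\begin{equation}\label{gain}
\tfrac12\gamma_w|\mathcal J|\leq\Phi(b)+\Phi(b')-\Phi(a)-\Phi(a')\leq d(\omega)+d(\omega')+\beta\theta\,\Sigma,
\end{equation}
where
$$
\Sigma=\sum_z\big(b_z\pi(s_z)+b'_z\pi'(s_z)-a_z\omega(s_z)-a'_z\omega'(s_z)\big).
$$
At each level we pair $b_z$ and $b'_z$ with the letters of $a$ and $a'$ from which they came. Mark the levels $1$ and $M$, the levels of the $n$ wrong labels, and the last level of each block in $\mathcal J$. A pair with a wrong label contributes at most $-2+4\varepsilon$ to $\Sigma$. Any other pair at a marked level contributes at most $4\varepsilon$. At distance $k\geq1$ from the marked levels we compare with the phase $\mu_z$. By Corollary \ref{local}, the pair contributes at most
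$$C(C\lambda)^{\min(k,R)}+CKR^3(\theta+\Delta).$$
Summing, we get
$$
\Sigma\leq-n+|\mathcal J|+2+CM\big((C\lambda)^R+KR^3(\theta+\Delta)\big).
$$
Since $\frac12\gamma_w\geq2\beta\theta$ and $\beta\geq\frac12$, the assertion follows from \eqref{IJ} and \eqref{gain}.
\end{proof}

\section{The periodic Gibbs measures}\label{periodic}

\begin{prop}\label{unique}
For each $\beta\in[\frac12,2]$ there is a number $\rho(\beta)$ for which i) and ii) of Theorem \ref{main} hold. The function $\rho$ is continuous and $p$ is $C^1$.
\end{prop}
\begin{proof}
Let $\mu,\mu'$ be $\Z^3$-invariant Gibbs measures, possibly equal. Suppose that $+w+$ occurs in the labels of $\mu$, and $-w-$ in those of $\mu'$, with positive probability. Pick ergodic components $\omega,\omega'$ independently. They $(R,0)$-follow their own labels for every $R$. Divide $[1,M]$ into blocks of length $|w|+2$, and let $\mathcal I$ be the set of blocks where the two words occur together. Then $\E|\mathcal I|\geq cM-1$ for some $c>0$, and the mean deficits are bounded by Lemma \ref{peierls}. Letting $M\to\infty$ in Proposition \ref{count} gives
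$$c\leq C\big((C\lambda)^R+KR^3\theta\big).$$
This is false when $R$ is large and $\theta$ is then small.

By S1), the words that occur with positive probability under some $\Z^3$-invariant Gibbs measure form a balanced set. All the corresponding sequences therefore have the same density $\rho(\beta)$. By S2) and Poincar\'e recurrence, the labels of every such measure have law $\nu_{\rho(\beta)}$.

There is thus a phase $\mu^a$ with labels $a$ for almost every $a\in X_{\rho(\beta)}$, and by taking limits for every $a$. It is unique and extremal by Corollary \ref{local}. Uniqueness implies that it depends continuously and equivariantly on $a$. This proves i) and the first part of ii).

A periodic Gibbs measure is dominated by a multiple of its average over translations, which is $\int\mu^a\,\mathrm d\nu_{\rho(\beta)}$. Its extremal decomposition is therefore carried by the $\mu^a$.

Finally, the unique $\Z^3$-invariant Gibbs measure depends continuously on $\beta$. So $p$ is $C^1$. Since the labels can be approximated uniformly by local functions, $\rho$ is continuous.
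\end{proof}

Set $J=J(\beta)=\tanh\beta\,(2-\tanh\beta)$. By \eqref{tanh},
\begin{equation}\label{bond}
\mu^a\big(\psi_{z-1}(\psi_z-2s_z)\big)=-Ja_{z-1}a_z+O(\lambda).
\end{equation}

\begin{lemma}\label{flip}
The word $--$ does not occur in $X_{\rho(\beta)}$, and $h\leq2\lambda J+C\lambda^2$ when $\rho(\beta)>0$. Furthermore, $\rho(\frac12)=0$ and $\rho(2)\geq\frac13$.
\end{lemma}
\begin{proof}
Reversing both spins throughout layer $z$ preserves the entropy. By \eqref{bond} it changes the expectation of $\sum_jU_j$ by
$$-2a_z\big(h-\lambda J(a_{z-1}+a_{z+1})\big)+O(\lambda^2).$$
If this were positive for some word of $X_{\rho(\beta)}$, we could reverse a positive fraction of the layers, no two of them adjacent, and gain an amount proportional to $M$. That contradicts the bound on the mean deficit. So
$$a_z\big(h-\lambda J(a_{z-1}+a_{z+1})\big)\geq-C\lambda^2 .$$
For $a_z=-1$ this forces $a_{z\pm1}=1$ and $h\leq2\lambda J+C\lambda^2$. Recall that $h=1.75\lambda$. Since $2J(\frac12)<1.43$, there are no minus signs at $\beta=\frac12$. Since $2J(2)>1.99$, the word $+++$ does not occur at $\beta=2$.
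\end{proof}

\section{The staircase}\label{stair}

\subsection{Repeating a segment}
Fix $\beta$ and $a\in X_{\rho(\beta)}$. Let $\Ent[i,k]$ be the entropy per unit area of $\mu^a$ on the levels $i,\dots,k$. The \emph{cost} of the segment $(i,k]$ is
$$
c(i,k)=(k-i)p(\beta)-\big(\Ent[i,k]-\Ent[i,i]\big)-\beta\sum_{z=i+1}^k\mu^a(U_z).
$$
Then $|c(i,k)|\leq C_K(k-i)$. By strong subadditivity of entropy and by Lemma \ref{peierls},
\begin{equation}\label{cost}
c(i,k)+c(k,l)\leq c(i,l),\qquad\int c(0,M)\,\mathrm d\nu_{\rho(\beta)}(a)\leq C_K .
\end{equation}
We call $(i,k]$ an \emph{$R$-loop} when $a_{i+j}=a_{k+j}$ for $|j|\leq R$.

\begin{lemma}\label{glue}
Let $(i,k]$ be an $R$-loop of length $L=k-i$. For each $n$ there is an invariant measure $\omega_n$ on the stack $[1,nL]$ which agrees with $\mu^a|_{(i,k]}$ on each of the $n$ consecutive blocks of $L$ levels, and which satisfies
\begin{align*}
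&\Ent(\omega_n)+\beta'\sum_z\omega_n(U_z)\\
&\qquad\geq n\Big(Lp(\beta)-c(i,k)+(\beta'-\beta)\sum_{z=i+1}^k\mu^a(U_z)-(C\lambda)^R\Big)-C
\end{align*}
for all $\beta'\in[\frac12,2]$. In particular,
\begin{equation}\label{loop}
L\big(p(\beta')-p(\beta)\big)\geq(\beta'-\beta)\sum_{z=i+1}^k\mu^a(U_z)-c(i,k)-(C\lambda)^R .
\end{equation}
\end{lemma}
\begin{proof}
We draw $n$ copies of $\mu^a|_{[i,k]}$ one after the other. Given the previous copies, draw the bottom layer of the next from the top layer of the last, using the coupling in Corollary \ref{local} b). Then draw the rest of it from the conditional distribution given its bottom layer. Finally discard all bottom layers and stack what remains.

The conditional entropy of a block given the earlier blocks does not increase if we also condition on its discarded layer, and it then equals $\Ent[i,k]-\Ent[i,i]$. The expectations of the $U_z$ are those of $\mu^a$, except for the vertical bonds at the junctions, where the error is at most $(C\lambda)^R/2$, and for the missing bond at the bottom. This proves the first inequality. Divide by $n$ and let $n\to\infty$ to get \eqref{loop}.
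\end{proof}

\subsection{Irrational densities}
Set $u_\beta(a)=\mu^a(U_0)$, so that $p'(\beta)=\int u_\beta\,\mathrm d\nu_{\rho(\beta)}$.

\begin{lemma}\label{energy}
On $X_{\rho(\beta)}$ we can write
$$
u_\beta(a)=k_\beta+\sum_{|j|\leq1}b_j(\beta)a_j+v_\beta(a),
$$
where $k_\beta$ and $b_j(\beta)$ are smooth in $\beta$, $|v_\beta|\leq C\lambda^2$, and $\sum_jb_j(\beta)\leq-\lambda/100$ when $\rho(\beta)>0$. If $a\in X_{\rho(\beta)}$ and $a'\in X_{\rho(\beta')}$ agree for $|j|<k$, then
\begin{equation}\label{var}
|v_\beta(a)-v_{\beta'}(a')|\leq C\lambda^24^{-k}+C_Kk^3|\beta-\beta'| .
\end{equation}
\end{lemma}
\begin{proof}
Write $t=\tanh\beta$. By \eqref{eps}, \eqref{tanh} and \eqref{bond},
$$
u_\beta(a)=2K+t+ha_0+\lambda\beta(1-t^2)a_0\big(ta_{-1}+(t-2)a_1\big)-\lambda Ja_{-1}a_0+O(\lambda^2).
$$
Since $--$ does not occur, $a_ja_{j+1}=a_j+a_{j+1}-1$. This gives the stated form, with
$$\sum_jb_j=h-2\lambda J-2\lambda\beta J'.$$
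As $2\beta J'\geq0.02$ on $[\frac12,2]$, the bound on this sum follows from Lemma \ref{flip}.

For $k\leq3$, \eqref{var} follows from $|v_\beta|\leq C\lambda^2$. For $k>3$ it follows from Corollary \ref{local} a). For the term of $U_0$ that contains $K$ we use here that $\min\{K\varepsilon,K(C\lambda)^k\}\leq K\sqrt\varepsilon\,(C\lambda)^{k/2}$, and \eqref{eps}.
\end{proof}

\begin{prop}\label{steep}
Suppose that $\beta<2$ and that $\rho(\beta)$ is irrational. There are infinitely many $R\in\mathbb N$ such that
$$
p'(\beta+2^{-R})-p'(\beta)\geq\frac{\lambda}{CR^2}\qquad\text{and}\qquad\rho(\beta+2^{-R})>\rho(\beta).
$$
\end{prop}
\begin{proof}
Write $\rho=\rho(\beta)$ and $\nu=\nu_\rho$. Let $q_-<q$ be consecutive denominators in the continued fraction of $\rho$, with $q$ large. Set $R=\lfloor q/8\rfloor$ and $\Delta=2^{-R}$. For $a\in X_\rho$, let $\tau=\tau(a)\geq1$ be least such that $(0,\tau]$ is an $R$-loop. Let $X=X(a)$ be the number of minus signs in $(0,\tau]$, less $\tau\rho$.

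The word $a_{-R}\cdots a_R$ takes $2R+2$ values. Applying Kac's formula to each of them, and using \eqref{cost} for the last statement, we get
\begin{equation}\label{kac}
\int\tau\,\mathrm d\nu=2R+2,\qquad\int X\,\mathrm d\nu=0,\qquad\int c(0,\tau)\,\mathrm d\nu\leq0 .
\end{equation}
Let $\eta$ be the distance from $q_-\rho$ to $\Z$. Then $\frac1{2q}<\eta<\frac1q$, and every $n\rho$ with $1\leq n<q$ has distance at least $\eta$ from $\Z$. The word $a_{-R}\cdots a_R$ is determined by the position of $\theta$ among $2R+2$ points on the circle. So $(0,q_-]$ is an $R$-loop with probability at least $1-(2R+2)\eta\geq\frac12$. In that case $\tau<q$ and $|X|\geq\eta$. Hence
\begin{equation}\label{Xplus}
\int X_+\,\mathrm d\nu=\frac12\int|X|\,\mathrm d\nu\geq\frac1{8q}.
\end{equation}

Next, any function $f$ of $n$ consecutive letters on $X_\rho$ is an affine function of these letters, with coefficients of total size at most $Cn^2\|f\|_\infty$. To see this, note that the word $a_0\cdots a_{n-1}$ changes with $\theta\in[0,1)$ only where one of the functions $\lfloor\theta+j\rho\rfloor$, $1\leq j\leq n$, jumps. Each of them jumps once, at its own point, and is affine in the letters.

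By \eqref{var}, $v_\beta$ is a sum over $k\geq0$ of functions of $a_{-k}\cdots a_k$ of norm at most $C\lambda^24^{-k}$. So Lemma \ref{energy} gives
$$
u_\beta(a)-p'(\beta)=\sum_{|j|\leq R}\tilde b_j\big(a_j-(1-2\rho)\big)+O(4^{-R}),\qquad\sum_j\tilde b_j\leq-\lambda/200 .
$$
On an $R$-loop we have $\sum_{z=1}^\tau(a_{z+j}-(1-2\rho))=-2X$ for all $|j|\leq R$. The quantity $E=\sum_{z=1}^\tau(\mu^a(U_z)-p'(\beta))$ therefore satisfies
$$E_+\geq\frac{\lambda}{100}X_+-C\tau4^{-R}.$$

Set $\mathcal D=p(\beta+\Delta)-p(\beta)-\Delta p'(\beta)\geq0$. Using \eqref{loop} with $\beta'=\beta+\Delta$ when $E>0$, and with $\beta'=\beta$ otherwise, we get
$$
\tau\mathcal D\geq\Delta E_+-c(0,\tau)-(C\lambda)^R .
$$
Integrate this and use \eqref{kac} and \eqref{Xplus}. For large $R$ we find that $\mathcal D\geq\lambda\Delta/(CR^2)$. By convexity this proves the first assertion.

Suppose that $\rho'=\rho(\beta+\Delta)\leq\rho$. Couple $\nu_\rho$ and $\nu_{\rho'}$ by using the same $\theta$. The two sequences differ somewhere in $|j|\leq k$ with probability at most $C(k+1)^2(\rho-\rho')$. Lemma \ref{energy} then gives
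$$
p'(\beta+\Delta)-p'(\beta)\leq\Big(-\frac{\lambda}{50}+C\lambda^2\Big)(\rho-\rho')+C4^{-R}+C_KR^3\Delta .
$$
For large $R$ this contradicts the first assertion.
\end{proof}

\begin{cor}\label{complete}
The function $\rho$ is non-decreasing, and iv) of Theorem \ref{main} holds.
\end{cor}
\begin{proof}
Suppose that $\beta_1<\beta_2$ and $\rho(\beta_1)>\rho(\beta_2)$. Take an irrational number between these values, and let $\beta$ be the last point of $[\beta_1,\beta_2]$ where $\rho$ takes this value. Then $\rho<\rho(\beta)$ on $(\beta,\beta_2]$, contrary to Proposition \ref{steep}.

Let $\alpha>0$. Every $\beta<2$ with $\rho(\beta)$ irrational is the centre of arbitrarily short intervals $I$ across which $p'$ increases by at least $|I|^\alpha$. By the Vitali covering lemma, the $\alpha$-dimensional Hausdorff measure of the set of these $\beta$ is at most $C(p'(2)-p'(\frac12))$. This set therefore has dimension zero. The other points of $\mathcal T$ are endpoints of the intervals $\rho^{-1}(r)$ with $r$ rational, or the point $2$, and there are only countably many of these.

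The set $\mathcal T$ is closed. It is non-empty and has no isolated points, because $\rho$ is continuous and not constant. So it is a Cantor set. Every neighbourhood of a point of $\mathcal T$ contains a point where $\rho$ is irrational, and Proposition \ref{steep} excludes H\"older continuity of $p'$ there.
\end{proof}

\subsection{Rational densities}

\begin{prop}\label{lock}
If $r$ is rational and $0<r<\rho(2)$, then $\rho^{-1}(r)$ has positive length.
\end{prop}
\begin{proof}
Assume that $\rho^{-1}(r)=\{\beta_0\}$. Let $q$ be the denominator of $r$, and take $W$, $W_\pm$ and $r_n^\pm$ from S3). For large $n$ there are $\beta_n^\pm$ with $\rho(\beta_n^\pm)=r_n^\pm$. Since $\rho$ is continuous and monotone, $\beta_n^\pm\to\beta_0$.

Fix a large $R$ and let $n>2R$. Consider the phase at $\beta_n^\pm$ whose labels have period $W^nW_\pm$. By \eqref{cost} the cost of a full period is at most zero. Split the period into the two $R$-loops
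$$W^RW_\pm W^R\qquad\text{and}\qquad W^{n-2R}.$$
By \eqref{loop} the second has cost at least $-(C\lambda)^R$. So by \eqref{cost} the first has cost at most $(C\lambda)^R$.

Repeat the first loop by Lemma \ref{glue}, and restrict the result to any $M$ consecutive levels near its bottom, discarding fewer than one loop at each end. We obtain a measure $\omega_\pm$ on the stack $[1,M]$ which $(R,\Delta_n)$-follows a word of period $W^{2R}W_\pm$. Here $\Delta_n=\max_\pm|\beta_n^\pm-\beta_0|$. Its deficit at $\beta_0$ satisfies
$$
\limsup_{M\to\infty}d(\omega_\pm)/M\leq2(C\lambda)^R+C_K\Delta_n .
$$

The two periodic words are balanced, and their densities lie on either side of $r$. One of them therefore has a subword of length $q$ with fewer than $qr$ minus signs, and the other has one with more. By S1), one contains $+w+$ and the other $-w-$ for some $w$ with $|w|\leq q-2$. In particular $\gamma_w\geq(\lambda/10)^{q}$.

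Both periods are at most $3Rq$. By averaging over relative shifts, we can align the two words so that $+w+$ and $-w-$ occur together on at least $M/(3Rq)^2-o(M)$ disjoint blocks. Apply Proposition \ref{count} at $\beta_0$ with $\theta=R^{-6}$. Letting $M\to\infty$ and then $n\to\infty$, we get
$$
\frac{R^{-6}}{(3Rq)^2}\leq C(C\lambda)^R+CKR^{-9}.
$$
This is false for large $R$.
\end{proof}

Theorem \ref{main} now follows from Proposition \ref{unique}, Lemma \ref{flip}, Corollary \ref{complete} and Proposition \ref{lock}.

\subsection{The result in terms of KMS states}
The quantum spin algebra $\mathfrak A=\bigotimes_{x\in\Z^3}M_4(\mathbb C)$ is the CAR algebra. Regard $H$ as an interaction with values in its diagonal. It generates a flow on $\mathfrak A$ which commutes with the translations. The $\beta$-KMS states of this flow are the Gibbs measures composed with the conditional expectation onto the diagonal, \cite{Br}.

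The flow is a generalized gauge action in the sense of \cite{Th1}. The vertices in the $n$'th level of the Bratteli diagram are the configurations on the $n$'th cubical shell around the origin. Any two vertices in consecutive levels are joined by one arrow, whose potential is the energy added by the new shell.

\begin{thm}
Let $\lambda$, $K$ and $\rho$ be as in Theorem \ref{main}. For $\beta\in[\frac12,2]$, let $S_\beta$ be the smallest closed face of the simplex of $\beta$-KMS states which contains the periodic ones. Then $S_\beta$ is affinely homeomorphic to the simplex of probability measures on $X_{\rho(\beta)}$, and the vertical translation corresponds to the shift. In particular:
\begin{itemize}
\item For every $q\geq4$ there is an interval of inverse temperatures on which $S_\beta$ has exactly $q$ extreme points.
\item For all $\beta$ outside a set of Hausdorff dimension zero, $S_\beta$ is finite dimensional.
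\item For uncountably many $\beta$ the extreme boundary of $S_\beta$ is a Cantor set and no extremal $\beta$-KMS state is periodic. Different irrational values of $\rho(\beta)$ give non-conjugate actions of $\Z^3$ on $S_\beta$.
\end{itemize}
\end{thm}
\begin{proof}
The measures $\mu^a$ form a compact set of extreme points in a Choquet simplex. Their mixtures therefore form a closed face, which is a copy of the probability measures on $X_{\rho(\beta)}$. This face contains all periodic states by Theorem \ref{main} ii). It is the smallest such face because $\nu_{\rho(\beta)}$ has full support.

The three items follow from Theorem \ref{main}. For the last statement, note that when $\rho$ is irrational the eigenvalues of the shift on $X_\rho$ are the powers of $e^{2\pi i\rho}$. They determine $\rho\in(0,\frac12)$.
\end{proof}

\end{document}
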